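\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\proof}[1][]{{\em Proof#1}.\ }

\newtheorem{theorem}{\indent\sc Theorem}
\newtheorem{lemma}{\indent\sc Lemma}
\newtheorem{prop}{\indent\sc Proposition}

\begin{document}

\title{Uniqueness of Gibbs states for gradient fields with nonconvex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the gradient field on $\Z^d$ with an even potential $V$ has at most one tempered ergodic Gibbs state of zero tilt whenever $xV'(x)$ is strictly increasing. This holds at every temperature and requires no convexity of $V$. For each $\gamma>1$ we construct a potential with $x^\gamma V'(x)$ strictly increasing and with coexisting phases, so the exponent $1$ is optimal.
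\end{abstract}

\footnotetext{2020 {\it MS Classification}: Primary 82B20, 60K35; Secondary 82B26, 52A40.}

\section{Introduction}\label{s:i}

Let $d\geq2$. We consider random functions $\phi:\Z^d\to\R$, given up to an additive constant, with the formal Hamiltonian $\sum_b V(\nabla_b\phi)$. The sum runs over the nearest neighbour bonds, and the inverse temperature is included in $V$. By a {\it potential} we mean a continuous even function $V$, strictly increasing on $[0,\infty)$, such that $V(0)=0$ and, for a fixed $p\geq1$,
\begin{equation}\label{e:pot}
 \int_\R e^{-V(x)}dx<\infty\,,\qquad V(x)\leq C(1+|x|^p)\,.
\end{equation}
A {\it flat state} is a shift invariant gradient Gibbs measure with $\E|\nabla_b\phi|^p<\infty$ whose slope vanishes almost surely (see Section~\ref{s:p}). The ergodic flat states are the usual tempered ergodic Gibbs measures of zero tilt.

For uniformly convex $V$ there is only one ergodic state of each tilt, by the theorem of Funaki and Spohn \cite{FS}. Sheffield \cite{Sh} extended this to convex $V$. Biskup and Koteck\'y \cite{BK} found a nonconvex potential with two ergodic states of zero tilt. This raises the problem of how much convexity is needed to exclude such a transition. We show that convexity in the logarithm of the gradient is enough:
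\begin{equation}\label{e:L}
 t\mapsto V(e^t)\quad\mbox{is strictly convex on }\R\,.
\end{equation}
If $V$ is differentiable on $(0,\infty)$, then (\ref{e:L}) says that $xV'(x)$ is strictly increasing.

\begin{theorem}\label{t:u}
Let $V$ be a potential satisfying (\ref{e:L}). Then $V$ has at most one flat state. This state is ergodic and invariant under $\phi\mapsto-\phi$, and it exists if $\int|x|^pe^{-V(x)}dx<\infty$. If $V(x)=o(|x|)$ at infinity and $p=1$, then every shift invariant Gibbs measure with integrable gradients is flat.
\end{theorem}

Condition (\ref{e:L}) does not depend on the temperature, and it is preserved by sums and maxima. It holds for every convex potential, for $\beta|x|^\alpha$ and $\beta((1+x^2)^\alpha-1)$ with arbitrary $\alpha,\beta>0$, and for $\beta\log(1+x^2)$ with $\beta>1/2$. It also holds for potentials such as $|x|^{1/2}+x^4$, for which $e^{-V}$ is neither log-concave nor a mixture of Gaussian densities. For $V=\beta|x|^\alpha$ with $\alpha<1$ we conclude that there is exactly one shift invariant Gibbs measure with integrable gradients.

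Strict convexity and (\ref{e:L}) are the cases $\gamma=0$ and $\gamma=1$ of the requirement that $x^\gamma V'(x)$ be strictly increasing. The requirement weakens as $\gamma$ grows, and our second result shows that one cannot go beyond $\gamma=1$.

\begin{theorem}\label{t:c}
For all $d\geq2$ and $\gamma>1$ there is a potential $V$, smooth on $\R\setminus\{0\}$, such that $x^\gamma V'(x)$ is strictly increasing on $(0,\infty)$ and $V$ has more than one flat state (with $p=1$).
\end{theorem}

Let us compare this with earlier work. The passage to nonconvex potentials is a long-standing theme of the subject, see the surveys \cite{F,Ve}. One line of research is perturbative. Cotar and Deuschel \cite{CD}, following \cite{CDM}, proved uniqueness for small nonconvex perturbations of uniformly convex potentials. Low temperatures and small tilts are studied by renormalization in \cite{AKM}.

A second line assumes that $e^{-V}$ is a mixture of centered Gaussian densities, which is the setting of \cite{BK}. Scaling limits for such models were obtained in \cite{BS,Y} and fluctuation estimates in \cite{BrS}; see \cite{Se} for localization with monotone potentials. For mixtures of two Gaussians, Buchholz \cite{Bu} proved uniqueness at zero tilt for all but countably many values of the mixing parameter. Theorem~\ref{t:u} needs no small parameter and no Gaussian representation, and it has no exceptional temperatures.

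We do not claim that (\ref{e:L}) is necessary for an individual potential. We also leave aside nonzero tilts for potentials which are not sublinear, and the borderline case in which $xV'(x)$ is constant on an interval.

The main outside ingredient in Theorem~\ref{t:u} is the logarithmic Brunn--Minkowski inequality. It was conjectured in \cite{BLYZ} and proved in the recent preprint \cite{O}, see also \cite{HZ,LSX}. We write the field as a mixture of uniform measures on symmetric polytopes, as is done for random surfaces in \cite{CP}. The inequality then makes the law of the mixing variables log-concave. For Gaussian mixtures a similar log-concavity comes from a determinant and was used in \cite{BrS,ENT}. We derive exponential concentration from it by a variant of Maurey's argument \cite{M}. The resulting estimates (Propositions~\ref{p:even} and~\ref{p:odd}) hold uniformly over all finite graphs. The proof of Theorem~\ref{t:c} is independent of \cite{O}. It uses chessboard estimates in the manner of \cite{KS,BK}.

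Section~\ref{s:p} fixes the notation and collects the geometric tools. Concentration is proved in Section~\ref{s:c}, and in Section~\ref{s:b} it is transferred to infinite volume. Section~\ref{s:f} deals with flat states and ends with the proof of Theorem~\ref{t:u}. Theorem~\ref{t:c} is proved in Section~\ref{s:x}.

\section{Preliminaries}\label{s:p}

General references for this section are \cite{F,Sh,Ga}. For a bond $b=(x,x+e_i)$ we let $\eta_b=\nabla_b\phi=\phi(x+e_i)-\phi(x)$. We identify the gradient $\eta$ with the function $\phi$ normalized by $\phi(0)=0$. The shifts are denoted by $\tau_x$, and $\I$ is the $\sigma$-field of shift invariant events. We put
$$
 z=e^{-V}\leq1\,,\qquad a=\int_\R z(x)dx\,.
$$
For finite $\Lambda\subset\Z^d$ let
$$
 Z^\phi_\Lambda=\int\prod_{b\cap\Lambda\neq\emptyset}z(\nabla_b\psi)\prod_{x\in\Lambda}d\psi(x)\,,\qquad \psi=\phi\ \mbox{ outside }\Lambda\,.
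$$
Let $\pi^\phi_\Lambda$ be the law of $\nabla\psi$ under the normalized integrand. A probability measure $\mu$ on gradients is a {\it Gibbs measure} if $\mu=\int\pi^\phi_\Lambda\,\mu(d\phi)$ for every finite $\Lambda$. In integrals of this kind we often take the gradients along a spanning tree or forest as coordinates. The Jacobian of this substitution is $1$.

Suppose that $\mu$ is shift invariant and $\E|\eta_b|^p<\infty$. By the mean ergodic theorem, $\phi(\pm ne_i)/n\to\pm u_i$ in $L^p(\mu)$. The random vector $u$ is called the {\it slope}. It is shift invariant, because $\phi(x+ne_i)-\phi(x)-\phi(ne_i)$ stays bounded in $L^p$ as $n\to\infty$. If $u=0$ almost surely, then the triangle inequality gives
\begin{equation}\label{e:flat}
 \max_{|x|_\infty\leq n}\E|\phi(x)|^p=o(n^p)\,.
\end{equation}

We next introduce a finite dimensional model. Let $B$ be a set of $N$ elements and let $H\neq\{0\}$ be a linear subspace of $\R^B$. The volume of $A\subset H$ is denoted by $|A|$. Let $\mu_H$ be the probability measure on $H$ with density proportional to $\prod_bz(x_b)$. For $y\in(0,1)^B$ we define the symmetric polytope
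$$
 P(y)=\{x\in H:\ z(x_b)\geq y_b\ \mbox{ for all }b\in B\}\,.
$$
Let $\nu$ be the normalized Lebesgue measure on $\{(x,y):x\in P(y)\}$. Under $\nu$ the law of $x$ is $\mu_H$. Given $x$, the variables $y_b$ are independent and uniform on $(0,z(x_b))$. Given $y$, the point $x$ is uniform on $P(y)$. The density of $y$ is proportional to $|P(y)|$.

The logarithmic Brunn--Minkowski inequality \cite{O} states that for origin symmetric convex bodies $K_0,K_1$ in a Euclidean space, with support functions $h_0,h_1$,
\begin{equation}\label{e:lbm}
 \big|\{x:\ x\cdot v\leq\sqrt{h_0(v)h_1(v)}\ \mbox{ for all }v\}\big|^2\geq|K_0|\,|K_1|\,.
\end{equation}
We use it in the following known form, cf.\ \cite{Sa}.

\begin{lemma}\label{l:lbm}
Let $K(t)=\{x\in H:|x_b|\leq e^{t_b}\mbox{ for all }b\}$, $t\in\R^B$. Then $|K(\frac{s+t}2)|^2\geq|K(s)|\,|K(t)|$.
\end{lemma}
\proof Choose $v_b\in H$ with $x\cdot v_b=x_b$ for $x\in H$. The support function of $K(t)$ is at most $e^{t_b}$ at $\pm v_b$. Hence for $K_0=K(s)$ and $K_1=K(t)$ the set in (\ref{e:lbm}) is contained in $K(\frac{s+t}2)$. \qed

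The next lemma holds for every potential.

\begin{lemma}\label{l:mon}
If $\Pi:H\to\R^k$ is linear and onto, and $R\geq1$, then
\begin{equation}\label{e:small}
 \mu_H(|\Pi x|_\infty\leq1)\geq R^{-k}\mu_H(|\Pi x|_\infty\leq R)\,.
\end{equation}
Furthermore,
\begin{equation}\label{e:dom}
 \mu_H(|x_b|>r)\leq\frac1a\int_{|s|>r}z(s)ds\,,\qquad b\in B,\ r>0\,.
\end{equation}
\end{lemma}
\proof By Brunn's theorem the volume of $P(y)\cap\{\Pi x=v\}$ is an even log-concave function of $v$. It is therefore nonincreasing along rays from the origin. Integrating in $y$ we get the same monotonicity for the density of $\Pi x$, and (\ref{e:small}) follows.

For (\ref{e:dom}) we may assume that $x_b$ does not vanish identically on $H$. We repeat the argument with $\Pi x=x_b$, leaving out the factor $z(x_b)$. It shows that the density of $x_b$ is $z$ multiplied by a nonincreasing function of $|x_b|$. This gives (\ref{e:dom}). \qed

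We also need a Pr\'ekopa--Leindler inequality for a nonlinear mean. Its proof is the standard one, see \cite{Ga}.

\begin{lemma}\label{l:pl}
Let $m:(0,\infty)^2\to(0,\infty)$ be a $C^1$ function with positive partial derivatives, and let $J=2\sqrt{\partial_1m\,\partial_2m}$. Suppose that nonnegative Borel functions $f_0,f_1,f$ on $(0,\infty)^B$ satisfy
$$
 \sqrt{f_0(s)f_1(t)}\leq f(m(s,t))\prod_bJ(s_b,t_b)\,,\qquad s,t\in(0,\infty)^B\,,
$$
where $m$ acts coordinatewise. Then $\int f_0\int f_1\leq(\int f)^2$.
\end{lemma}
\proof We may assume that $f_0,f_1$ are bounded and have bounded supports. Let $N=1$. By homogeneity we may take $\int f_0=\int f_1=1$. The quantile functions $s(r),t(r)$ of $f_0,f_1$ satisfy $f_0(s)s'=f_1(t)t'=1$ a.e.\ on $(0,1)$. The function $w=m(s,t)$ is increasing and $w'\geq J(s,t)\sqrt{s't'}$ a.e. Thus
$$
 \int f\geq\int_0^1f(w)w'\,dr\geq\int_0^1\sqrt{f_0(s)s'\,f_1(t)t'}\,dr=1\,.
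$$
For $N>1$ we fix the last coordinates and apply the induction hypothesis to the sections. We then apply the case $N=1$ to their integrals. \qed

The letters $c,C$ stand for positive constants which may vary between occurrences. They may depend on $d$, $V$, $p$ and on the parameters indicated, but never on $B$ or $H$.

\section{Concentration}\label{s:c}

In this section we assume (\ref{e:L}). We first treat the variables $y_b$.

\begin{prop}\label{p:even}
For every $\eps\in(0,1)$ there is $c=c(\eps)$ with the following property. Suppose that $F:(0,1)^B\to\R$ satisfies
$$
 |F(y)-F(y')|\leq\frac1N\sum_b|y_b-y_b'|\,.
$$
Let $m_F$ be a median of $F$ under $\nu$, and let $\tilde F(x)=\E_\nu(F(y)\mid x)$. Then
\begin{eqnarray}
 \nu(|F-m_F|\geq\eps)&\leq&4e^{-cN}\,,\label{e:cy}\\
 \mu_H(|\tilde F-m_F|\geq2\eps)&\leq&4\eps^{-1}e^{-cN}\,.\label{e:cx}
\end{eqnarray}
\end{prop}
\proof Let $\ell:(0,\infty)\to\R$ be the inverse of $t\mapsto V(e^t)$. It is increasing and strictly concave, and $\ell(0+)=-\infty$. The vector $w=(-\log y_b)_{b\in B}$ has a probability density of the form
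$$
 f(w)={\rm const}\cdot e^{-\sum_bw_b}\,|K(\ell(w))|\,,\qquad w\in(0,\infty)^B\,.
$$
For $s,t>0$ we put
$$
 M(s,t)=\ell^{-1}\Big(\frac{\ell(s)+\ell(t)}2\Big)\,,\qquad D(s,t)=\frac{s+t}2-M(s,t)\,.
$$
Then $D(s,t)>0$ for $s\neq t$. If $s\leq t$ and $\Delta>0$, then $M=M(s,t)\leq t$, and by concavity
$$
 \ell(M+\Delta/2)-\ell(M)\geq\tfrac12\big(\ell(t+\Delta)-\ell(t)\big)\,.
$$
Hence $M(s,t+\Delta)\leq M+\Delta/2$, so that $D(s,\cdot)$ is nondecreasing on $[s,\infty)$. The function $s\mapsto D(s,s+\eps/4)$ is continuous and positive, and it tends to $\eps/8$ as $s\to0$. With $s_0=\log(2/\eps)$ we conclude that
$$
 \delta_0=\inf\{D(s,t):\ s\wedge t\leq s_0+1,\ |s-t|\geq\eps/4\}>0\,.
$$

Choose a smooth nondecreasing function $\xi$, equal to $0$ on $[0,\eps/4]$ and to $1$ on $[\eps/2,\infty)$. Choose a smooth nonincreasing function $\zeta$, equal to $1$ on $[0,s_0]$ and to $0$ on $[s_0+1,\infty)$. We define
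$$
 \rho(s,t)=\xi(|s-t|)^2\zeta(s\wedge t)\,,\qquad m(s,t)=\frac{s+t}2-\delta\rho(s,t)\,,
$$
where $\delta=\delta_0\wedge(32\|\xi'\|_\infty^2)^{-1}$. The function $m$ is smooth and symmetric, and $m\geq M>0$. For $s<t$ we have
$$
 \partial_sm\geq\tfrac12+2\delta\xi\xi'\zeta>0\,,\qquad\partial_tm=\tfrac12-2\delta\xi\xi'\zeta>0\,.
$$
Therefore
$$
 J^2\geq1-16\delta^2\|\xi'\|_\infty^2\rho\geq1-\delta\rho/2\geq e^{-\delta\rho}\,.
$$
Now let $s,t\in(0,\infty)^B$. Since $m\geq M$, Lemma~\ref{l:lbm} gives
$$
 |K(\ell(m(s,t)))|^2\geq|K(\ell(s))|\,|K(\ell(t))|\,.
$$
Combining the last two estimates we obtain
\begin{equation}\label{e:gain}
 f(m(s,t))\prod_bJ(s_b,t_b)\geq\sqrt{f(s)f(t)}\,\exp\Big(\frac\delta2\sum_b\rho(s_b,t_b)\Big)\,.
\end{equation}

Let $A_0=\{F\leq m_F\}$ and $A_1=\{F\geq m_F+\eps\}$, regarded as sets of vectors $w$. If $s\in A_0$ and $t\in A_1$, then $|e^{-s_b}-e^{-t_b}|\geq\eps/2$ for at least $\eps N/2$ indices $b$. For each of them $|s_b-t_b|\geq\eps/2$ and $s_b\wedge t_b\leq s_0$, so $\rho(s_b,t_b)=1$. By (\ref{e:gain}), Lemma~\ref{l:pl} applies to $f{\bf 1}_{A_0}$, $f{\bf 1}_{A_1}$ and $e^{-\delta\eps N/4}f$. It yields
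$$
 \nu(A_0)\nu(A_1)\leq e^{-\delta\eps N/2}\,.
$$
The same bound holds for $-F$, which proves (\ref{e:cy}). Since $|F-m_F|\leq1$, we have
$$
 |\tilde F(x)-m_F|\leq\eps+\nu(|F-m_F|\geq\eps\mid x)\,,
$$
and (\ref{e:cx}) follows from Markov's inequality. \qed

We will use (\ref{e:cx}) together with the identity
\begin{equation}\label{e:mom}
 \E_\nu\Big(\prod_b(k_b+1)y_b^{k_b}\,\Big|\,x\Big)=\prod_bz(x_b)^{k_b}\,,\qquad k_b=0,1,2,\dots
\end{equation}
These estimates see only the absolute values $|x_b|$. The next one takes care of the signs.

\begin{prop}\label{p:odd}
Suppose that $F:H\to\R$ is odd and
$$
 |F(x)-F(x')|\leq\frac1N\sum_b(|x_b-x_b'|\wedge1)\,.
$$
Then $\mu_H(|F|\geq\eps)\leq Ce^{-cN}$ for $\eps\in(0,1)$, where $c=c(\eps)$ and $C=C(\eps)$.
\end{prop}
\proof By (\ref{e:dom}) we can choose $r=r(\eps)\in(0,1/2)$ such that $\nu(y_b<2r)\leq\eps/4$ for all $b$. The function $N^{-1}\sum_b\big(1\wedge(2-y_b/r)_+\big)$ has mean at most $\eps/4$, so its median is at most $\eps/2$. Let $Y$ be the set of those $y$ for which $y_b<r$ holds for at most $\eps N$ indices. By (\ref{e:cy}), $\nu(y\notin Y)\leq4e^{-cN}$.

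We consider the quadratic form
$$
 Q_y(x)=\frac1N\sum_{b:\,y_b\geq r}x_b^2\,.
$$
Given $x$, the variables $x_b^2{\bf 1}_{\{y_b\geq r\}}$ are independent and bounded by a constant depending on $r$. Their conditional means are
$$
 x_b^2\big(1-r/z(x_b)\big)_+=q(z(x_b))\,,
$$
where $q$ is a continuous function on $[0,1]$. By Hoeffding's inequality, $Q_y(x)$ is within $\eps^2/20$ of $N^{-1}\sum_bq(z(x_b))$ outside a set of measure $2e^{-cN}$. We approximate $q$ uniformly by a polynomial and apply (\ref{e:mom}) and (\ref{e:cx}). This gives a number $\bar q$ such that
\begin{equation}\label{e:Q}
 \nu(|Q_y(x)-\bar q|>\eps^2/10)\leq Ce^{-cN}\,.
\end{equation}

For $y\in Y$ let
$$
 G_y=\{x\in P(y):|Q_y(x)-\bar q|\leq\eps^2/10\}\,,\qquad A_y=G_y\cap\{F\geq\eps\}\,.
$$
If $x,x'\in A_y$, then
$$
 2\eps\leq F(x)-F(-x')\leq\eps+\frac1N\sum_{b:\,y_b\geq r}|x_b+x_b'|\leq\eps+Q_y(x+x')^{1/2}\,.
$$
By the parallelogram identity,
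$$
 Q_y\Big(\frac{x-x'}2\Big)=\frac{Q_y(x)+Q_y(x')}2-\frac{Q_y(x+x')}4<\bar q-\frac{\eps^2}{10}\,.
$$
Thus $\frac12(A_y-A_y)\subset P(y)\setminus G_y$. The set $A_y$ is compact, and the Brunn--Minkowski inequality gives $|A_y|\leq|P(y)\setminus G_y|$. Integrating over $y\in Y$ we get
$$
 \mu_H(F\geq\eps)\leq\nu(y\notin Y)+2\nu(|Q_y(x)-\bar q|>\eps^2/10)\,.
$$
The claim follows from (\ref{e:Q}) and the symmetry of $\mu_H$. \qed

\section{Boundary conditions}\label{s:b}

We keep the assumption (\ref{e:L}). Let $\Lambda_n=[-n,n]^d\cap\Z^d$ and $\partial\Lambda_n=\{x:|x|_\infty=n\}$. Let $B_n$ be the set of bonds contained in $\Lambda_n$, and let $H_n\subset\R^{B_n}$ be the space of gradients of functions on $\Lambda_n$. We write $\mu_n=\mu_{H_n}$ and
$$
 Z_n=\int\prod_{b\in B_n}z(\nabla_b\psi)\prod_{x\in\Lambda_n\setminus\{x_0\}}d\psi(x)\,,\qquad\psi(x_0)=0\,.
$$
The value of $Z_n$ does not depend on the choice of $x_0\in\Lambda_n$.

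\begin{lemma}\label{l:bd}
For $n\geq2$ and $x_0\in\partial\Lambda_n$,
$$
 \mu_n\big(|\psi(x)-\psi(x_0)|\leq1\mbox{ for all }x\in\partial\Lambda_n\big)\geq\exp(-Cn^{d-1}\log n)\,.
$$
\end{lemma}
\proof The function $V(e^t)-t$ is convex, and $e^{t-V(e^t)}$ is integrable. Hence $V(e^t)-t$ grows at least linearly as $t\to\infty$, and the right side of (\ref{e:dom}) is at most $Cr^{-c}$. By the union bound, with probability at least $1/2$ all the differences $|\psi(x)-\psi(x_0)|$ are at most $R=n^C$. It remains to apply (\ref{e:small}) with $k=\#\partial\Lambda_n-1$. \qed

\begin{prop}\label{p:tr}
Let $\mu$ be a flat state. Alternatively, let $V(x)=o(|x|)$ and let $\mu$ be a shift invariant Gibbs measure with integrable gradients. If $A_n\subset H_n$ and $\mu_n(A_n)\leq Ce^{-\kappa n^d}$ for some $\kappa>0$, then $\mu(\eta|_{B_n}\in A_n)\to0$.
\end{prop}
\proof In the integral defining $\pi^\phi_{\Lambda_n}$ we discard all the bonds leaving $\Lambda_n$ except one, and we use that one to integrate out the additive constant. This gives
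$$
 \pi^\phi_{\Lambda_n}(\eta|_{B_n}\in A_n)\leq a\,\mu_n(A_n)\,Z_n/Z^\phi_{\Lambda_n}\,.
$$
By the Gibbs property and Markov's inequality it suffices to prove that
\begin{equation}\label{e:ratio}
 n^{-d}\,\E\log_+\big(Z_n/Z^\phi_{\Lambda_n}\big)\to0\,.
\end{equation}

Fix $\eps\in(0,1/2)$. Let $n$ be large and let $k=n-\lceil\eps n\rceil$. We attach the vertices of $\Lambda_n\setminus\Lambda_k$ to $\Lambda_k$ by a forest and discard the remaining bonds outside $B_k$. It follows that
$$
 Z_n\leq Z_k\,e^{C\eps n^d}\,.
$$
To estimate $Z^\phi_{\Lambda_n}$ from below we put
$$
 \bar\phi(x)=\Big(1\wedge\frac{(|x|_\infty-k)_+}{n-k}\Big)\phi(x)\,.
$$
Thus $\bar\phi=0$ on $\Lambda_k$ and $\bar\phi=\phi$ outside $\Lambda_n$. Fix $x_0\in\partial\Lambda_k$ and restrict the integration to those $\psi$ for which
$$
 |\psi-\bar\phi|\leq1\mbox{ on }\Lambda_n\setminus\Lambda_k\,,\qquad|\psi(x_0)|\leq1\,,\qquad|\psi-\psi(x_0)|\leq1\mbox{ on }\partial\Lambda_k\,.
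$$
Let $\mathcal L$ be the set of bonds which meet $\Lambda_n$ and do not belong to $B_k$. We have $\#\mathcal L\leq C\eps n^d$. If $b\in\mathcal L$ has initial point $x$, then
$$
 |\nabla_b\psi|\leq4+|\nabla_b\bar\phi|\leq X_b:=4+|\eta_b|+|\phi(x)|/(\eps n)\,.
$$
Lemma~\ref{l:bd} now yields
$$
 \log_+\big(Z_n/Z^\phi_{\Lambda_n}\big)\leq C\eps n^d+Cn^{d-1}\log n+\sum_{b\in\mathcal L}V(X_b)\,.
$$
If $\mu$ is flat, then by (\ref{e:pot}) and (\ref{e:flat}) we have $\E V(X_b)\leq C(\mu)$ for all $b\in\mathcal L$ once $n$ is large. We get (\ref{e:ratio}) by letting $n\to\infty$ and then $\eps\to0$.

In the second case, for each $\theta>0$ we have $V(x)\leq\theta|x|+C_\theta$, and $\E X_b\leq C(\mu)/\eps$. Hence
$$
 n^{-d}\sum_{b\in\mathcal L}\E V(X_b)\leq C(\mu)(\theta+\eps C_\theta)\,.
$$
Here we let $n\to\infty$, $\eps\to0$ and $\theta\to0$, in this order. \qed

\section{Flat states}\label{s:f}

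We first construct flat states for general potentials. Let $L\geq4$ be even, and let $\Prob_L$ be the measure $\mu_H$ for the space $H$ of gradients of functions on the torus $(\Z/L\Z)^d$. By periodic extension we also regard $\Prob_L$ as a law on gradients on $\Z^d$.

Let $\vartheta$ be the reflection in a pair of opposite lattice hyperplanes of the torus. Pin $\phi$ at a vertex of these hyperplanes. Given the values on the hyperplanes, the two halves of the field are independent, and their laws are mirror images of each other. Hence
\begin{equation}\label{e:rp}
 \E_L\,[F\cdot(F\circ\vartheta)]\geq0
\end{equation}
for every bounded function $F$ of the gradients in one closed half of the torus.

\begin{lemma}\label{l:tor}
Let $V$ be a potential with $\int|x|^pe^{-V}dx<\infty$, and let $G$ be bounded and continuous. Suppose that $V_\lambda=V+\lambda G$ is a potential for all $\lambda$ in a compact interval. Let $L\to\infty$ and $\lambda_L\to\lambda$ along a sequence, with $\lambda_L$ in this interval. Then the measures $\Prob_L$ for $V_{\lambda_L}$ have a weak limit point, and every limit point is a flat state for $V_\lambda$.
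\end{lemma}
\proof By (\ref{e:dom}) the $p$-th moments of the gradients are bounded. This gives tightness, and every limit point $\mu$ is shift invariant with $\E|\eta_b|^p<\infty$.

Let $g$ be a bounded continuous local function and let $\Lambda$ be finite. We take as coordinates the gradients along a forest joining $\Lambda$ to its complement. Dominated convergence then shows that $\pi^\phi_\Lambda(g)$ is continuous in $\phi$. It is Lipschitz in $\lambda$, uniformly in $\phi$, because $G$ is bounded. Therefore the identity $\E_L\,\pi^\phi_\Lambda(g)=\E_L\,g$, valid for large $L$, passes to the limit, and $\mu$ is a Gibbs measure.

Finally, (\ref{e:rp}) gives
$$
 \E\,\big[\tanh(\phi(ne_i)/n)\tanh(\phi(-ne_i)/n)\big]\geq0\,.
$$
Letting $n\to\infty$ we get $-\E\tanh^2u_i\geq0$, so $u=0$ almost surely. \qed

\proof[ of Theorem \ref{t:u}] Existence follows from Lemma~\ref{l:tor} with $G=0$. Let $\mu$ be any measure as in Proposition~\ref{p:tr}. For a bounded function $g$ of $\eta|_{B_r}$, $r\geq1$, we put
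$$
 g_n=\frac1{\#\Lambda_{n-r}}\sum_{x\in\Lambda_{n-r}}g\circ\tau_x\,,\qquad n\geq2r\,.
$$
This is a function on $H_n$, and $g_n\to\E(g\mid\I)$ in $L^1(\mu)$. We will show that $\E(g\mid\I)$ is a constant which does not depend on $\mu$.

First let $g=\prod_{b\in B_r}z(\eta_b)^{k_b}$. By (\ref{e:mom}) we have $g_n=C(g)\tilde F_n$, where $F_n$ satisfies the assumption of Proposition~\ref{p:even} with $H=H_n$. Hence there are numbers $a_n$, independent of $\mu$, such that for every $\eps>0$ the probability $\mu_n(|g_n-a_n|\geq\eps)$ is exponentially small in $n^d$. By Proposition~\ref{p:tr}, $g_n-a_n\to0$ in $\mu$-probability. Thus $\E(g\mid\I)=\lim a_n$. These monomials form a multiplicative class, and $z$ is injective on $[0,\infty)$. By the monotone class theorem, $\E(g\mid\I)$ is a constant independent of $\mu$ for every bounded Borel function $g$ of $(|\eta_b|)_{b\in B_r}$.

Next let $g$ be bounded, Borel and even, that is $g(-\eta)=g(\eta)$. The four oriented gradients around a plaquette add up to zero. By the Gibbs property any three of them have a joint density. So, almost surely, no proper nonempty subset of them adds up to zero, on any plaquette. Suppose that $\eta$ has this property, and that $\eta'\in H_r$ satisfies $|\eta'_b|=|\eta_b|$ for all $b\in B_r$. Then $\eta'=\pm\eta$ on each plaquette of $\Lambda_r$, and the sign is the same on two plaquettes with a common bond. Since $d\geq2$, it follows that $\eta'=\pm\eta$ on $B_r$. Consequently,
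$$
 g(\eta)=\max\{g(\eta'):\ \eta'\in H_r,\ |\eta'_b|=|\eta_b|\mbox{ for }b\in B_r\}\qquad\mu\mbox{-a.s.}
$$
The right side is a Borel function of the absolute values, so the previous case applies.

Finally let $g$ be bounded, Lipschitz and odd. Then $g_n/C(g)$ satisfies the assumption of Proposition~\ref{p:odd}. Proposition~\ref{p:tr} gives $g_n\to0$ in $\mu$-probability, so $\E(g\mid\I)=0$.

Every bounded Lipschitz local function is the sum of an even and an odd one, and such functions determine the measure. We conclude that there is at most one $\mu$, and that it is ergodic and symmetric. In particular its slope is constant and equal to its own negative. This proves the last assertion of the theorem as well. \qed

\section{Coexistence of phases}\label{s:x}

If all gradients are of order $e^t$, then the entropy per bond is about $t/d$ and the energy per bond is about $V(e^t)$. We will make the difference a wide double well.

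Choose a smooth positive function $k$ on $\R$ such that
$$
 k(s)=\frac1d+\frac{s^3-s}{12d}\,,\qquad|s|\leq2\,.
$$
We require that $k<1/d$ on $(-\infty,-2]$ and $k>1/d$ on $[2,\infty)$, that $k(s)=e^s$ near $-\infty$, and that $k=3$ near $+\infty$. Let $U$ be a smooth function equal to $0$ on $(-\infty,-1/2]$ and to $-1$ on $[1/2,\infty)$. We put
$$
 K_\lambda(s)=\int_{-\infty}^sk(r)dr+\lambda U(s)\,,\qquad W_\lambda(s)=K_\lambda(s)-s/d\,,\qquad w_\lambda=\min W_\lambda\,.
$$
We fix $\lambda_0>0$ so small that for $|\lambda|\leq\lambda_0$ we have $K_\lambda'>0$, and the set of minimum points of $W_\lambda$ is $\{-1\}$, $\{-1,1\}$ or $\{1\}$ according as $\lambda<0$, $\lambda=0$ or $\lambda>0$. Note that $W_\lambda$ grows linearly at $\pm\infty$. For $T\geq1$ we define
\begin{equation}\label{e:V}
 V_\lambda(x)=TK_\lambda\big(T^{-1}\log|x|\big)\,,\qquad V_\lambda(0)=0\,.
\end{equation}
For large $|x|$ we have $V_\lambda(x)=3\log|x|+{\rm const}$. Hence these are potentials to which Lemma~\ref{l:tor} applies with $p=1$. Since $K_\lambda''/K_\lambda'$ is bounded,
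\begin{equation}\label{e:gamma}
 x\frac{d}{dx}\log\big(x^\gamma V_\lambda'(x)\big)\geq\gamma-1-C/T\,,\qquad x>0\,.
\end{equation}
In this section the constants depend only on $d$, $k$, $U$ and $\lambda_0$, unless indicated otherwise.

Let $s_b=T^{-1}\log|\eta_b|$ and $I_\pm=\pm[1/2,3/2]$. A set of bonds has {\it type} $\pm$ if $s_b\in I_\pm$ for all its bonds. We consider two cases. In case (a), $|\lambda|\leq\lambda_0$ and both types are {\it allowed}. In case (b), $\lambda=\pm\lambda_0$ and only the type $\pm$ is allowed. A set of bonds is {\it bad} if it is not of an allowed type. We identify a unit cube of the lattice with the set of its bonds.

\begin{lemma}\label{l:ch}
Let $\delta>0$. If $T$ is large enough, then for all large even $L$, in both cases and for every set $S$ of unit cubes of the torus,
\begin{equation}\label{e:ch}
 \Prob_L(\mbox{all cubes in $S$ are bad})\leq\delta^{\#S}\,.
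\end{equation}
\end{lemma}
\proof The event that a cube is bad is invariant under the reflections of the cube. By (\ref{e:rp}) and the chessboard estimate (\cite{FILS}, \cite[Section 5]{Bi}), the left side of (\ref{e:ch}) is at most $\Prob_L(\mbox{all cubes are bad})^{\#S/L^d}$. We estimate the latter probability.

At each corner of a cube there meet $d$ of its bonds, and adjacent corners share a bond. So a bad cube has a bad corner. Let us call the $d$ bonds $(v,v+e_i)$ the {\it star} of the vertex $v$. The stars partition the bonds. By the reflection symmetry of $\Prob_L$,
\begin{equation}\label{e:star}
 \Prob_L(\mbox{all cubes are bad})\leq2^d\,\Prob_L(\mbox{at least $2^{-d}L^d$ stars are bad})\,.
\end{equation}
For $s\in\R^d$ let
$$
 \Psi(s)=\sum_iK_\lambda(s_i)-\min_is_i=\sum_iW_\lambda(s_i)+\Big(\frac1d\sum_is_i-\min_is_i\Big)\,.
$$
The minimum of $\Psi$ is $dw_\lambda$. It is attained only at the points $(s_*,\dots,s_*)$ with $W_\lambda(s_*)=w_\lambda$. By compactness there is $\kappa>0$ such that $\Psi\geq dw_\lambda+\kappa$ on bad stars, in both cases and uniformly in $\lambda$. Since $K_\lambda$ is increasing, we also have $\Psi(s)\geq dW_\lambda(\min_is_i)$.

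We represent the torus by $\{0,\dots,L-1\}^d$ and pin $\phi$ at the root $(L-1,\dots,L-1)$. A vertex is {\it inner} if all its coordinates are at most $L-2$. The number of inner vertices is $n_0=(L-1)^d$. At each inner vertex we select a bond of its star with the least value of $s_b$. At every other vertex $v$, except the root, we select a fixed bond $(v,v+e_i)$ with $v_i\leq L-2$. The selected bonds form a spanning tree. We split the partition function according to the $d^{n_0}$ possible trees, and in each part we use the gradients along the tree as coordinates.

Suppose that $b$ is the bond selected at an inner vertex. The weight of the star of this vertex is
$$
 \frac{e^{-T\Psi}}{|\eta_b|}\leq e^{-(T-1)(dw_\lambda+\kappa{\bf 1}_{\rm bad})}\,\frac{e^{-dW_\lambda(s_b)}}{|\eta_b|}\,.
$$
The integral of the last fraction with respect to $\eta_b$ equals $2T\int e^{-dW_\lambda(s)}ds\leq CT$. At the other vertices we keep only the weight of the selected bond, and its integral is at most $C(T)$. Hence the event on the right of (\ref{e:star}) contributes to the partition function at most
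$$
 (CT)^{n_0}\,C(T)^{L^d-n_0}\exp\Big(-(T-1)\big(dw_\lambda n_0+\kappa(2^{-d}L^d-dL^{d-1})\big)\Big)\,.
$$
For a lower bound we restrict all values of $\phi$ to $[0,e^{Ts_*}]$. This shows that the whole partition function is at least
$$
 \exp\big(Ts_*(L^d-1)-dL^dTK_\lambda(s_*)\big)=\exp\big(-Tdw_\lambda L^d-Ts_*\big)\,.
$$
Therefore, uniformly in $\lambda$,
$$
 \limsup_{L\to\infty}\,\Prob_L(\mbox{all cubes are bad})^{1/L^d}\leq CTe^{-(T-1)\kappa2^{-d}}\,.
$$
The right side is less than $\delta$ for large $T$. \qed

\proof[ of Theorem \ref{t:c}] Let $\delta>0$ be small, depending on $d$ only. We fix $T$ so large that Lemma~\ref{l:ch} holds and the right side of (\ref{e:gamma}) is positive. Let
$$
 \chi_v=1\wedge(s_b+1/2)_+\,,\qquad b=(v,v+e_1)\,.
$$
This is a continuous function of $\eta_b$. It equals $1$ or $0$ when the cube with lowest corner $v$ has type $+$ or $-$, respectively. By case (b) of Lemma~\ref{l:ch} we have $\E_L\chi_0\leq\delta$ for $\lambda=-\lambda_0$ and $\E_L\chi_0\geq1-\delta$ for $\lambda=\lambda_0$. By continuity there is $\lambda_L$ with $\E_L\chi_0=1/2$.

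We pass to a subsequence along which $\lambda_L\to\lambda$ and $\Prob_L\to\mu$. By Lemma~\ref{l:tor}, $\mu$ is a flat state for $V=V_\lambda$, and $\E\chi_0=1/2$. The event that a cube is bad is open. So (\ref{e:ch}), in case (a), holds for $\mu$ and for every finite set $S$ of cubes.

We label the cubes by their lowest corners. Two cubes with neighbouring labels share a bond, so if neither is bad, then they have the same type. Consider a two-dimensional coordinate plane through $v$ and $v+ne_i$. In this plane there are at most $8^j$ self-avoiding paths of $j$ sites from a given site, with diagonal steps allowed. Each of them consists of bad cubes with probability at most $\delta^j$. Thus there is almost surely no infinite bad path, and the Peierls argument applies. It shows that $v$ and $v+ne_i$ are joined by a nearest neighbour path of cubes which are not bad, with probability at least
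$$
 1-2\sum_{j\geq1}j(8\delta)^j\geq1-\frac1{8d}\,.
$$
Any $x\in\Z^d$ can be reached from $0$ by $d$ segments parallel to the axes. Hence $\chi_0=\chi_x\in\{0,1\}$ with probability at least $7/8$, and $\E\chi_0\chi_x\geq3/8$ for all $x$.

Let $\bar\chi$ be the upper limit of the averages of $\chi_x$ over $\Lambda_n$. By the ergodic theorem, $\E\bar\chi=1/2$ and $\E\bar\chi^2\geq3/8$. So the event $A=\{\bar\chi>1/2\}$ satisfies $0<\mu(A)<1$. This event is shift invariant, and it is not affected by changing $\phi$ at finitely many sites. Therefore $\mu(\,\cdot\mid A)$ and $\mu(\,\cdot\mid A^c)$ are two different flat states for $V$. \qed

\end{document}
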